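\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Dloc}{\D_{\rm loc}}
\newcommand{\rmC}{{\rm C}}
\newcommand{\rmL}{{\rm L}}
\newcommand{\rmM}{{\rm M}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Pbf}{\mathbf{P}}
\newcommand{\Ebf}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{{\rm d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cco}{\overline{\rm conv}\,}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
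\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Markov solutions of martingale problems\\ with prescribed marginals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract:}~We prove that every solution of a Kolmogorov forward equation is the family of one-dimensional marginals of a cadlag \emph{Markov} process solving the corresponding martingale problem. The operator is only required to satisfy the positive maximum principle on a dense algebra. Its coefficients may be measurable, unbounded and degenerate, explosion is allowed, and no uniqueness is assumed. In particular, the Markovian projection of an Itô semimartingale with integrable characteristics can always be chosen to be a Markov process. We also prove Kellerer's theorem in every dimension: probability measures on $\R^d$ which increase in the convex order are the marginals of a Markov martingale. These results follow from a selection theorem for convex sets of contractions between Hilbert spaces.\par}

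\smallskip
{\small\noindent{\bf MSC2020 Subject Classification:}~Primary 60J25; Secondary 60G44, 60J76, 35Q84, 47D07\par}

\section{Introduction}

The martingale problem is the most flexible way to attach a Markov process to an operator. To treat Lévy-type operators with unbounded coefficients, Gradinaru and Haugomat \cite{GH17a} introduced a space of exploding paths and its local Skorokhod topology. They then showed that, for continuous coefficients, a well-posed martingale problem on this space defines a locally Feller process \cite{GH17b}. In this approach the Markov property itself is deduced from uniqueness, which is hard to check and may fail when the coefficients are rough or degenerate.

Two classical results survive without uniqueness. Krylov's selection theorem \cite{Kr73} (see also \cite[Ch.~12]{SV06} and \cite[\S4.5]{EK86}) gives a Markov solution when the coefficients are continuous, but its marginals are dictated by the selection procedure. The superposition principle gives a solution whose marginals are any prescribed solution of the forward equation $\partial_t\mu_t=L_t^*\mu_t$, but this solution need not be Markov. The principle goes back to Echeverría \cite{Ec82}; see \cite{BK93,Ku98} for abstract operators, \cite[Ch.~8]{AGS08} for vector fields, \cite{Fi08,Tr16,BRS21} for diffusions and \cite{RXZ20} for Lévy-type operators.

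Can one have the Markov property and the prescribed marginals together? The answer is known to be positive under uniqueness or extremality assumptions (see \cite[Theorem 4.4.2]{EK86} and Borkar \cite{Bo91}). For the continuity equation on the line there is the Markov-quantile process of Boubel and Juillet \cite{BJ22,BJ21}, who ask about higher dimensions. Markov measures on continuous paths have recently been studied by Pitcho \cite{Pi26a}, who treats in \cite{Pi26b} vector fields that are singular at countably many times. The same question arises for the so-called Markovian projection of a semimartingale \cite{Gy86,BS13,LL24}: its coefficients depend only on the time and the current state, but the constructions do not give a Markov process in general.

An elementary example shows what has to be done. The equation
\[
\dot x_t=2\sqrt{|x_t|}
\]
has the solutions $x_t=0$ and $x_t=(t-1)|t-1|$. If one of them is chosen by tossing a coin, the process is not Markov at time $1$. Tossing a new coin at time $1$ repairs this without changing the marginals. Such a repair is always possible at finitely many times. The difficulty is to pass to the limit, because the Markov property is not preserved by weak convergence, even with fixed marginals. For instance, let $U$ be uniform on $[0,1]$ and let $\zeta_n$ be its $n$-th binary digit. The Markov chains $(\zeta_n,U,\zeta_n)$ converge in law to $(\zeta,U,\zeta)$ with $\zeta$ independent of $U$, and this limit is not Markov.

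This obstacle is familiar from another problem. Kellerer \cite{Ke72} proved in 1972 that probability measures on $\R$ which increase in the convex order are the marginals of a Markov martingale. He passed to the limit by means of Lipschitz martingale kernels, which are available only in dimension one. In $\R^d$, Hirsch and Roynette \cite{HR13} obtained a martingale and left the Markov property open. Pammer, Robinson and Schachermayer \cite{PRS22} obtained a Markov martingale after a Gaussian regularisation of the marginals.

We answer both questions positively, with no regularity assumption. Theorem \ref{thmSup} is a superposition principle whose conclusion includes the Markov property, and Theorem \ref{thmKel} is Kellerer's theorem in $\R^d$. To our knowledge both problems were open. The processes we obtain are Markov at every time for their natural filtration. Examples show that one cannot also require the strong Markov property or homogeneity in time (Remark \ref{rkSharp}).

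As in \cite{Ke72}, we consider sets of admissible transition operators which are stable under composition. Kellerer needed composition to behave well under weak limits on these sets. The new point is that \emph{convexity} can replace this hypothesis. We pass to a minimal family of convex sets and, by working inside small slices of them, build approximations that converge in norm. The combination of minimal sets with small slices is borrowed from the proof of the Ryll-Nardzewski theorem by Namioka and Asplund \cite{NA67}. Using nearly extreme points to compensate for a lack of compactness is also classical for differential inclusions \cite{DP82}.

The plan is the following. In Section \ref{secSel} we state the selection theorem and deduce Kellerer's theorem. Section \ref{secMP} deals with martingale problems, explosion and Lévy-type operators. The selection theorem is proved in Section \ref{secProof}.

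\section{Markov selection with prescribed marginals}\label{secSel}

\subsection{Convex systems of contractions}

All Hilbert spaces are real, and a contraction is a linear operator of norm at most $1$. The set of contractions between two Hilbert spaces is always given the weak operator topology, generated by the maps $K\mapsto\langle h,Kf\rangle$. It is compact for this topology, but composition is not jointly continuous.

\begin{definition}[Convex system]
Let $(H_t)_{t\geq0}$ be Hilbert spaces. A \emph{convex system} is a family $\Kc=(\Kc_{s,t})_{0\leq s<t}$ such that
\begin{enumerate}
\item[a)] $\Kc_{s,t}$ is a non-empty closed convex set of contractions from $H_t$ to $H_s$,
\item[b)] if $s<t<u$, $A\in\Kc_{s,t}$ and $B\in\Kc_{t,u}$, then $AB\in\Kc_{s,u}$.
\end{enumerate}
\end{definition}

No continuity or measurability in time is required. The following theorem is the core of the paper. Its proof occupies Section \ref{secProof}.

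\begin{theorem}[Selection]\label{thmSel}
For every convex system $\Kc$ there exist $K_{s,t}\in\Kc_{s,t}$ such that
\[
K_{s,t}K_{t,u}=K_{s,u}\qquad\text{for all }0\leq s<t<u.
\]
\end{theorem}

\subsection{Markov processes and Kellerer's theorem}

Let $\mu,\nu$ be probability measures on a Polish space $E$. We write $\mu(f)$ for $\int f\,\d\mu$. Let $\rmM(\mu,\nu)$ be the set of positivity preserving contractions $K:\rmL^2(\nu)\to\rmL^2(\mu)$ such that $K1=1$ and $K^*1=1$. This set is convex and compact. As is well known, its elements are the operators
\[
Kf(x)=\int f(y)\,k(x,\d y),
\]
where $k$ is a probability kernel such that $\mu(\d x)k(x,\d y)$ is a coupling of $\mu$ and $\nu$. They extend to contractions from $\rmL^1(\nu)$ to $\rmL^1(\mu)$. For $f\in\rmL^1(\nu)$ and $g\in\rmL^1(\mu)$,
\begin{equation}\label{eqLsc}
K\mapsto\|Kf-g\|_{\rmL^1(\mu)}\quad\text{is convex and lower semi-continuous on }\rmM(\mu,\nu).
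\end{equation}
Indeed, it is the supremum over $|h|\leq1$ of the affine maps $K\mapsto\mu(h(Kf-g))$. Each of these is continuous, as a uniform limit of the maps obtained by truncating $f$.

For a process $X$ we set $\Fc_t:=\sigma(X_s,\ s\leq t)$. The process, or its law, is called \emph{Markov} if $\Ebf[f(X_t)\,|\,\Fc_s]=\Ebf[f(X_t)\,|\,X_s]$ for all $s<t$ and all bounded Borel $f$.

\begin{corollary}[Markov selection]\label{corMarkov}
Let $(\mu_t)_{t\geq0}$ be probability measures on $E$ and let $\Kc$ be a convex system with $\Kc_{s,t}\subset\rmM(\mu_s,\mu_t)$. There exist a Markov process $X$ and operators $K_{s,t}\in\Kc_{s,t}$ such that $X_t$ has law $\mu_t$ for every $t$, and
\[
\Ebf[f(X_t)\,|\,\Fc_s]=K_{s,t}f(X_s)\qquad\text{for all }s<t\text{ and }f\in\rmL^1(\mu_t).
\]
\end{corollary}

\begin{proof}
Take $K_{s,t}$ from Theorem \ref{thmSel}, with kernels $k_{s,t}$. For $t_1<\dots<t_n$ consider the measure $\mu_{t_1}(\d x_1)k_{t_1,t_2}(x_1,\d x_2)\cdots k_{t_{n-1},t_n}(x_{n-1},\d x_n)$. It gives to a product $f_1(x_1)\cdots f_n(x_n)$ of bounded functions the integral
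\[
\mu_{t_1}\big(f_1K_{t_1,t_2}(f_2\cdots K_{t_{n-1},t_n}f_n)\big).
\]
Setting one $f_i$ equal to $1$ shows that these measures are consistent. Kolmogorov's extension theorem provides $X$, and the same formula gives the conditional expectations.
\end{proof}

\begin{theorem}[Kellerer's theorem in $\R^d$]\label{thmKel}
Let $(\mu_t)_{t\geq0}$ be probability measures on $\R^d$ with finite first moments, such that $t\mapsto\mu_t(\Phi)$ is non-decreasing for every convex $\Phi:\R^d\to\R$. Then there exists a Markov martingale $X$ such that $X_t$ has law $\mu_t$ for every $t$. If $t\mapsto\mu_t$ is weakly right-continuous, $X$ can be chosen cadlag.
\end{theorem}

\begin{proof}
Let $p_1,\dots,p_d$ be the coordinate functions and set
\[
\Kc_{s,t}:=\{K\in\rmM(\mu_s,\mu_t)\ |\ Kp_i=p_i\text{ for }1\leq i\leq d\}.
\]
These sets are convex, stable under composition, and closed by \eqref{eqLsc}. They are non-empty by Strassen's theorem \cite[Theorem 8]{St65}, according to which two integrable laws on $\R^d$ in convex order admit a martingale coupling. The process given by Corollary \ref{corMarkov} is therefore a Markov martingale.

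Its right limits $X_{t+}$ along the rationals form a cadlag process, and $\Ebf[X_{t+}\,|\,\Fc_t]=X_t$. If $\mu$ is right-continuous, $X_{t+}$ has the law of $X_t$. Jensen's inequality for the strictly convex function $\sqrt{1+|x|^2}$ is then an equality, so $X_{t+}=X_t$ almost surely.
\end{proof}

\begin{remark}
The paper \cite{PRS22} contains a family on $\R^4$ for which there is no Markov martingale. There the Markov property refers to a right-continuous filtration. This is a stronger requirement than the one above, as Remark \ref{rkSharp} illustrates.
\end{remark}

\section{Forward equation and martingale problem}\label{secMP}

\subsection{The Markovian superposition principle}

We use the setting of \cite{GH17a}. The state space $S$ is locally compact, Hausdorff and second countable, and $S^\Delta=S\cup\{\Delta\}$ is its one-point compactification, with $\Delta$ isolated if $S$ is compact. The space of cadlag paths in $S^\Delta$ is denoted by $\D(S^\Delta)$.

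Let $\Ac$ be a dense subalgebra of $\rmC_0(S)$. Let $L$ be a linear map which sends each $f\in\Ac$ to a real Borel function $(t,x)\mapsto L_tf(x)$ on $\R_+\times S$. Our only assumption is the \emph{positive maximum principle}:
\[
f\in\Ac,\quad f(x)=\sup\nolimits_Sf\geq0\qquad\Longrightarrow\qquad L_tf(x)\leq0\ \text{ for all }t.
\]
We set $f(\Delta)=L_tf(\Delta)=0$ for $f\in\Ac$. Adding the constants to $\Ac$ gives a dense subalgebra $\Ac^\Delta$ of $\rmC(S^\Delta)$, to which $L$ is extended by $L_t1=0$. Then
\begin{equation}\label{eqMin}
L_tf(x)\geq0\quad\text{whenever $f\in\Ac^\Delta$ attains its minimum over $S^\Delta$ at $x$.}
\end{equation}
A sub-probability measure on $S$ is identified with a probability measure on $S^\Delta$.

\begin{definition}[Forward equation, martingale problem]
A Borel family $(\mu_t)_{t\geq0}$ of sub-probability measures on $S$ \emph{solves the forward equation} if, for all $f\in\Ac$ and $t\geq0$,
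\begin{equation}\label{eqFwd}
\int_0^t\mu_r(|L_rf|)\,\d r<\infty\qquad\text{and}\qquad\mu_t(f)=\mu_0(f)+\int_0^t\mu_r(L_rf)\,\d r.
\end{equation}
A probability measure $\Pbf$ on $\D(S^\Delta)$ \emph{solves the martingale problem} if, for all $f\in\Ac$, the canonical process satisfies $\Ebf\int_0^t|L_rf(X_r)|\,\d r<\infty$ for every $t$, and
\[
M^f_t:=f(X_t)-\int_0^tL_rf(X_r)\,\d r\quad\text{is an $(\Fc_t)$-martingale.}
\]
\end{definition}

The marginals of a solution of the martingale problem clearly solve the forward equation. Our main result is a strong converse.

\begin{theorem}[Markovian superposition principle]\label{thmSup}
For every solution $(\mu_t)_{t\geq0}$ of the forward equation, there exists a Markov solution of the martingale problem under which $X_t$ has law $\mu_t$ for every $t\geq0$.
\end{theorem}

We first record a consequence for uniqueness. For continuous coefficients it follows from Krylov's theorem, whereas here the functions $Lf$ are only measurable.

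\begin{corollary}[Markov solutions decide uniqueness]
Suppose that $L$ does not depend on time and that $Lf$ is bounded for every $f\in\Ac$. If the martingale problem has at most one Markov solution for each initial law, then it has at most one solution for each initial law.
\end{corollary}

\begin{proof}
By Theorem \ref{thmSup}, two solutions with the same initial law have the same marginals. Uniqueness of the marginals for every initial law implies uniqueness in law \cite[Corollary 4.4.3]{EK86}.
\end{proof}

To prove the theorem we encode the martingale problem by inequalities which involve only two times. Fix a solution $(\mu_t)$ of the forward equation, and note that \eqref{eqFwd} extends to $\Ac^\Delta$. For $s<t$ and $f,\varphi\in\Ac^\Delta$ set
\[
c_{s,t}(f,\varphi):=\int_s^t\mu_r\big(|L_rf-\varphi|+(t-r)|L_r\varphi|\big)\,\d r.
\]

\begin{lemma}\label{lmSys}
Let $\Kc_{s,t}$ be the set of $K\in\rmM(\mu_s,\mu_t)$ such that
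\begin{equation}\label{eqTwo}
\|Kf-f-(t-s)\varphi\|_{\rmL^1(\mu_s)}\leq c_{s,t}(f,\varphi)\qquad\text{for all }f,\varphi\in\Ac^\Delta.
\end{equation}
Then $\Kc$ is a convex system.
\end{lemma}

We deduce the theorem first, and prove the lemma afterwards.

\begin{proof}[Proof of Theorem \ref{thmSup}]
Let $X$ be the $S^\Delta$-valued Markov process obtained from Lemma \ref{lmSys} and Corollary \ref{corMarkov}.

\smallskip\noindent
\emph{Step 1: $X$ has a cadlag modification.} For $f\in\Ac^\Delta$, inequality \eqref{eqTwo} with $\varphi=0$ reads
\begin{equation}\label{eqQuasi}
\Ebf\big|\Ebf[f(X_t)-f(X_s)\,|\,\Fc_s]\big|\leq c_{s,t}(f,0)=\int_s^t\mu_r(|L_rf|)\,\d r.
\end{equation}
Consider a finite set of times in $[0,T]$. By \eqref{eqQuasi}, a discrete integral of a predictable $\{0,1\}$-valued sequence against $f(X)$ has expectation at most $c_{0,T}(f,0)$. Doob's argument then bounds the mean number of upcrossings of $[\alpha,\beta]$ by
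\[
\big(c_{0,T}(f,0)+\|f\|_\infty+|\alpha|\big)/(\beta-\alpha).
\]
Hence $f(X)$ almost surely has left and right limits along the rationals at all times. Letting $f$ run through a countable dense subset of $\Ac^\Delta$ and using the compactness of $S^\Delta$, we get the same property for $X$. Moreover, \eqref{eqQuasi} applied to $f$ and $f^2$ gives
\[
\Ebf\big[(f(X_t)-f(X_s))^2\big]\leq c_{s,t}(f^2,0)+2\|f\|_\infty c_{s,t}(f,0),
\]
so $X$ is continuous in probability. Its right limits therefore form a cadlag modification. Let $\Pbf$ be the law of this modification. It has the same finite-dimensional distributions as $X$, so it is Markov with the same marginals and the same operators $K_{s,t}$.

\smallskip\noindent
\emph{Step 2: $\Pbf$ solves the martingale problem.} Let $f\in\Ac$. The integrability condition follows from \eqref{eqFwd}. For $a<b$ and $\varphi\in\Ac^\Delta$ write
\begin{multline*}
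M^f_b-M^f_a=\big(f(X_b)-f(X_a)-(b-a)\varphi(X_a)\big)\\
-\int_a^b(L_rf-\varphi)(X_r)\,\d r-\int_a^b\big(\varphi(X_r)-\varphi(X_a)\big)\,\d r.
\end{multline*}
We apply \eqref{eqTwo} to the first term and \eqref{eqQuasi} to the third. Since $\int_a^bc_{a,r}(\varphi,0)\,\d r=\int_a^b(b-r)\mu_r(|L_r\varphi|)\,\d r$, this gives
\begin{equation}\label{eqLoc}
\Ebf\big|\Ebf[M^f_b-M^f_a\,|\,\Fc_a]\big|\leq2c_{a,b}(f,\varphi).
\end{equation}
Fix $s<t$ and $\eps>0$. Continuous functions on $[s,t]\times S^\Delta$ are dense in $\rmL^1(\d r\,\mu_r(\d x))$, and they are uniform limits of step functions of time with values in $\Ac^\Delta$. So there exist $s=t_0<\dots<t_n=t$ and $\varphi_j\in\Ac^\Delta$ such that
\[
\sum_{j<n}\int_{t_j}^{t_{j+1}}\mu_r(|L_rf-\varphi_j|)\,\d r\leq\eps.
\]
Cut each $[t_j,t_{j+1}]$ into intervals of length at most $\delta$, use \eqref{eqLoc} with $\varphi_j$ on each of them, and sum. We obtain
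\[
\Ebf\big|\Ebf[M^f_t-M^f_s\,|\,\Fc_s]\big|\leq2\eps+2\delta\sum_{j<n}c_{t_j,t_{j+1}}(\varphi_j,0).
\]
Letting $\delta\to0$ and then $\eps\to0$ shows that $M^f$ is a martingale.
\end{proof}

In the next proof, the use of convex polynomials comes from the proof of Echeverría's theorem (see \cite[Theorem 4.9.17]{EK86}). The duality argument is of Strassen's type (see \cite{St65,GRST17}).

\begin{proof}[Proof of Lemma \ref{lmSys}]
The sets $\Kc_{s,t}$ are closed and convex by \eqref{eqLsc}.

\smallskip\noindent
\emph{Step 1: stability under composition.} For $A\in\Kc_{s,t}$ and $B\in\Kc_{t,u}$,
\begin{multline*}
ABf-f-(u-s)\varphi=A\big(Bf-f-(u-t)\varphi\big)\\
+\big(Af-f-(t-s)\varphi\big)+(u-t)(A\varphi-\varphi).
\end{multline*}
The norm of the right-hand side in $\rmL^1(\mu_s)$ is at most
\[
c_{t,u}(f,\varphi)+c_{s,t}(f,\varphi)+(u-t)c_{s,t}(\varphi,0)=c_{s,u}(f,\varphi).
\]

It remains to prove that $\Kc_{s,t}\neq\emptyset$. By compactness it suffices to satisfy \eqref{eqTwo} for finitely many pairs $(f_i,\varphi_i)$, $1\leq i\leq k$. We use the vector notation
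\[
F:=(f_i)_i,\qquad\varphi:=(\varphi_i)_i,\qquad F_r:=F+(t-r)\varphi,\qquad c:=(c_{s,t}(f_i,\varphi_i))_i.
\]

\smallskip\noindent
\emph{Step 2: an inequality for convex functions.} Let $\lambda\in\R_+^k$ and let $\Phi:\R^k\to\R$ be convex, with $|\Phi(z)-\Phi(z')|\leq\sum_i\lambda_i|z_i-z_i'|$. We claim that
\begin{equation}\label{eqCvx}
\mu_s(\Phi(F_s))\leq\mu_t(\Phi(F))+\lambda\cdot c.
\end{equation}
Let $O$ be a closed ball containing the ranges of $F_r$, $s\leq r\leq t$, and let $P$ be a polynomial which is convex on $O$. For fixed $r$ and $x$, the function $y\mapsto P(F_r(y))-\nabla P(F_r(x))\cdot F_r(y)$ belongs to $\Ac^\Delta$ and is minimal at $x$. So \eqref{eqMin} gives $L_r(P(F_r))\geq\nabla P(F_r)\cdot L_rF_r$. Now $P(F_r)$ is a polynomial in $r$ with coefficients in $\Ac^\Delta$. By \eqref{eqFwd}, $r\mapsto\mu_r(P(F_r))$ is absolutely continuous, with derivative
\[
\mu_r\big(L_r(P(F_r))-\nabla P(F_r)\cdot\varphi\big)\geq\mu_r\Big(\nabla P(F_r)\cdot\big(L_rF-\varphi+(t-r)L_r\varphi\big)\Big).
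\]
Integrating over $[s,t]$ yields \eqref{eqCvx} for $P$, with $\sup_O|\partial_iP|$ in place of $\lambda_i$. To reach $\Phi$, mollify it, add a small positive multiple of $|z|^2$, and approximate the result in $\rmC^2(O)$ by polynomials. This produces polynomials $P_n$, convex on $O$, such that $P_n\to\Phi$ uniformly on $O$ and $\limsup_n\sup_O|\partial_iP_n|\leq\lambda_i$. The claim follows.

\smallskip\noindent
\emph{Step 3: duality.} Let $\Lambda$ be the convex set of pairs $(\lambda,h)\in\R_+^k\times\rmC(S^\Delta)^k$ with $\sum_i\lambda_i=1$ and $|h_i|\leq\lambda_i$. The function
\[
\Psi(K;\lambda,h):=\mu_s\big(h\cdot(F_s-KF)\big)-\lambda\cdot c
\]
is affine in $(\lambda,h)$. It is affine and continuous in $K$ on the compact convex set $\rmM(\mu_s,\mu_t)$. The minimax theorem \cite{Fa53} therefore gives $\min_K\sup_\Lambda\Psi=\sup_\Lambda\min_K\Psi$. Since
\[
\sup\nolimits_\Lambda\Psi(K;\cdot)=\max_i\big(\|Kf_i-f_i-(t-s)\varphi_i\|_{\rmL^1(\mu_s)}-c_i\big),
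\]
it is enough to prove that $\min_K\Psi(K;\lambda,h)\leq0$ for each $(\lambda,h)\in\Lambda$. By Kantorovich duality \cite[Theorem 1.3]{Vi03},
\[
\max_K\mu_s(h\cdot KF)=\inf\big(\mu_s(w_1)+\mu_t(w_2)\big),
\]
where the infimum is over continuous $w_1,w_2$ with $w_1(x)+w_2(y)\geq h(x)\cdot F(y)$ for all $x,y$. Given such a pair, set $\Phi(z):=\sup_x(h(x)\cdot z-w_1(x))$. Then $\Phi(F)\leq w_2$ and $w_1+\Phi(F_s)\geq h\cdot F_s$. As \eqref{eqCvx} applies to $\Phi$,
\[
\mu_s(w_1)+\mu_t(w_2)\geq\mu_s\big(w_1+\Phi(F_s)\big)-\lambda\cdot c\geq\mu_s(h\cdot F_s)-\lambda\cdot c.
\]
Taking the infimum gives $\min_K\Psi(K;\lambda,h)\leq0$.
\end{proof}

\subsection{Explosion and Lévy-type operators}

Let $\xi:=\inf\{t\geq0\ |\ X_{t-}=\Delta\text{ or }X_t=\Delta\}$. A path of $\D(S^\Delta)$ belongs to the space $\Dloc(S)$ of exploding paths exactly when it stays at $\Delta$ from time $\xi$ on \cite[\S3.2]{GH17a}. Theorem \ref{thmSup} has no growth assumption, so it also covers solutions which come back from infinity, such as $\mu_t=\delta_{\tan t}$ for $Lf=(1+x^2)f'$. The next criterion excludes this.

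\begin{proposition}[No return from infinity]\label{propRet}
Let $\Pbf$ be a solution of the martingale problem, with marginals $(\mu_t)$. Suppose that there are $f_n\in\Ac$ such that $0\leq f_n\leq1$, $f_n\to1$ pointwise on $S$, and
\[
\int_0^t\mu_r\big((L_rf_n)^+\big)\,\d r\longrightarrow0\qquad\text{for every }t.
\]
Then $\Pbf$ is carried by $\Dloc(S)$, and $\Pbf(\xi>t)=\mu_t(S)$.
\end{proposition}

\begin{proof}
Let $U$ be an open neighbourhood of $\Delta$ and let $\sigma\leq\xi$ be the entrance time into $U$. Optional sampling for $M^{f_n}$ gives
\[
\Ebf[f_n(X_t);\,\xi\leq t]\leq\Ebf[f_n(X_t);\,\sigma\leq t]\leq\sup\nolimits_{\overline U}f_n+\int_0^t\mu_r\big((L_rf_n)^+\big)\,\d r.
\]
Shrink $U$ to $\Delta$ and then let $n\to\infty$. We get $\Pbf(X_t\in S,\ \xi\leq t)=0$ for every $t$, and we conclude by right-continuity.
\end{proof}

Now take $S=\R^d$, $\Ac=\rmC_c^\infty(\R^d)$ and
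\begin{multline}\label{eqLevy}
L_tf(x)=\tfrac12{\rm tr}\big(q_t(x)\nabla^2f(x)\big)+v_t(x)\cdot\nabla f(x)\\
+\int\big(f(x+y)-f(x)-y\cdot\nabla f(x)\mathbf 1_{|y|\leq1}\big)N_t(x,\d y).
\end{multline}
Here the non-negative symmetric matrix $q_t(x)$, the vector $v_t(x)$ and the Lévy measure $N_t(x,\cdot)$ are arbitrary Borel functions of $(t,x)$. Set
\begin{multline*}
\Gamma_t(x):=\frac{|q_t(x)|+(v_t(x)\cdot x)^-+\int_{|y|\leq1}|y|^2N_t(x,\d y)}{1+|x|^2}\\
+\int_{|y|>1}\Big(\frac{|y|}{1+|x|}\wedge1\Big)N_t(x,\d y).
\end{multline*}

\begin{corollary}[Lévy-type operators]\label{corLevy}
Let $(\mu_t)$ solve the forward equation for \eqref{eqLevy}, and suppose that $\int_0^t\mu_r(\Gamma_r\mathbf 1_{\R^d})\,\d r<\infty$ for every $t$. Then the martingale problem has a Markov solution with marginals $(\mu_t)$. Every solution with these marginals is carried by $\Dloc(\R^d)$. It does not explode if $\mu_t(\R^d)=1$ for all $t$, and its paths are continuous if $N=0$.
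\end{corollary}

\begin{proof}
The operator satisfies the positive maximum principle, so Theorem \ref{thmSup} applies. Let $f_n(x):=\chi(|x|/n)$, where $\chi$ is smooth, non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Uniformly in $n\geq1$,
\[
|\nabla f_n(x)|\leq\frac C{1+|x|},\qquad|\nabla^2f_n(x)|\leq\frac C{1+|x|^2},\qquad v\cdot\nabla f_n(x)\leq C\frac{(v\cdot x)^-}{1+|x|^2}.
\]
Hence $(L_tf_n)^+\leq C'\Gamma_t$. Since $L_tf_n\to0$ pointwise, Proposition \ref{propRet} applies by dominated convergence.

Suppose that $N=0$. Let $O$ be a closed ball and $2O$ the concentric ball of double radius. Choose a non-negative $f\in\Ac^\Delta$ equal to $0$ near $O$ and to $1$ outside $2O$. Then $L_tf=0$ on $O$. By optional sampling, almost surely on $\{X_s\in O\}$, the process is in $2O$ when it first leaves $O$ after time $s$. Using all rational $s$ and all balls with rational centre and radius, we see that no jump starts from a point of $\R^d$.
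\end{proof}

\begin{corollary}[Markovian projection]
Let $Z$ be an $\R^d$-valued semimartingale whose characteristics, for the truncation $y\mathbf 1_{|y|\leq1}$, have densities $(\widetilde v_t,\widetilde q_t,\widetilde N_t)$ with respect to $\d t$. Suppose that, for every $t$,
\[
\Ebf\int_0^t\Big(|\widetilde v_r|+|\widetilde q_r|+\int(|y|^2\wedge1)\widetilde N_r(\d y)\Big)\d r<\infty.
\]
Let $v_t(x)$, $q_t(x)$ and $N_t(x,\cdot)$ be Borel versions of the conditional expectations of $\widetilde v_t$, $\widetilde q_t$ and $\widetilde N_t$ given $Z_t=x$. Then there is a cadlag Markov process $X$ in $\R^d$ which solves the martingale problem for \eqref{eqLevy}, and such that $X_t$ has the law of $Z_t$ for every $t$. It is continuous if $Z$ is.
\end{corollary}

\begin{proof}
Let $\mu_t$ be the law of $Z_t$. Borel versions are obtained by disintegration with respect to $\d t\,\mu_t(\d x)$. By Itô's formula $(\mu_t)$ solves the forward equation. Since $\Gamma\leq|q|+|v|+\int(|y|^2\wedge1)N(\d y)$, Jensen's inequality shows that Corollary \ref{corLevy} applies.
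\end{proof}

\begin{remark}\label{rkSharp}
1) Let $q=0$ and $N=0$ in Corollary \ref{corLevy}. Then $L_t(f^2)=2fL_tf$, so the martingales $M^f$ are constant and the paths are integral curves of $v$. Thus every weakly continuous probability solution of $\partial_t\mu_t+{\rm div}(v_t\mu_t)=0$ with $\int_0^t\mu_r(|v_r|)\,\d r<\infty$ for all $t$ is represented by a Markov measure on integral curves. For a curve of finite energy in the quadratic Wasserstein space, one may take the velocity of minimal norm \cite[Theorem 8.3.1]{AGS08}. This gives a Markov representation of minimal kinetic energy in every dimension; the case $d=1$ is in \cite{BJ21}.

2) The Markov property in Theorem \ref{thmSup} cannot be required for the filtration $(\Fc_{t+})$, so neither can the usual strong Markov property. Take $d=1$, $q=0$, $N=0$, $v(x)=2\,{\rm sign}(x)\sqrt{|x|}$ and $\mu_t=\frac12(\delta_{t^2}+\delta_{-t^2})$. By continuity of the paths, the only solution with these marginals is $X_t=\pm t^2$ with a uniform sign. This sign is $\Fc_{0+}$-measurable, although $X_0=0$.

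3) Homogeneity in time cannot be required either, even if $L$ does not depend on time. With the same $v$, let $\mu_t$ be the Dirac mass at $((t-1)^+)^2$. Then $X_0=X_1=0$ and $X_2=1$.
\end{remark}

\section{Proof of the selection theorem}\label{secProof}

A \emph{subsystem} of $\Kc$ is a convex system $\Kc'$ with $\Kc'_{s,t}\subset\Kc_{s,t}$ for all $s<t$. By compactness, the intersection of a totally ordered family of subsystems is a subsystem. Zorn's lemma thus provides a minimal subsystem. Replacing $\Kc$ by it, \emph{we assume in this section that $\Kc$ has no proper subsystem}. We must show that each $\Kc_{s,t}$ is a singleton.

We set $\Kc_{t,t}:=\{{\rm id}\}$. Operators act coordinatewise on the Hilbert spaces $H_t^k$, $k\geq1$. For $f\in H_t^k$, the set $\Kc_{s,t}f:=\{Kf\ |\ K\in\Kc_{s,t}\}$ is convex and weakly compact in $H_s^k$. Since the operators are contractions, $\dist(x,\Kc_{s,t}f)$ is $1$-Lipschitz in $x$ and in $f$, and $\diam(\Kc_{s,t}f)$ is $2$-Lipschitz in $f$.

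A \emph{trajectory} on a set $Q\subset\R_+$ is a family $f_t\in H_t^k$, $t\in Q$, with $k$ fixed, such that
\[
f_a\in\Kc_{a,b}f_b\qquad\text{for all }a<b\text{ in }Q.
\]
We will use two simple facts.
\begin{itemize}
\item \emph{Gluing.} If $\max Q=\min Q'=t$, trajectories on $Q$ and $Q'$ which agree at $t$ form a trajectory on $Q\cup Q'$.
\item \emph{Extension.} If $a\geq0$ is smaller than every point of a non-empty set $Q$, a trajectory on $Q$ extends to $Q\cup\{a\}$. Indeed, for $b<b'$ in $Q$ we have $\Kc_{a,b}f_b\subset\Kc_{a,b'}f_{b'}$. These nested weakly compact sets have a common point, which we take as $f_a$.
\end{itemize}

The theorem reduces to the existence of trajectories on intervals.

\begin{proposition}\label{propTraj}
For all $s<u$ and $g\in H_u$, there is a trajectory $(g_t)$ on $[s,u]$ with $g_u=g$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmSel}]
Fix $s<u$ and $g\in H_u$, and take such a trajectory. Set
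\[
\Kc'_{a,b}:=\{K\in\Kc_{a,b}\ |\ Kg_b=g_a\}\qquad\text{if }s\leq a<b\leq u,
\]
and $\Kc'_{a,b}:=\Kc_{a,b}$ for all other pairs. These sets are non-empty, closed, convex and stable under composition. By minimality $\Kc'=\Kc$, so all elements of $\Kc_{s,u}$ take the same value at $g$. As $g$ is arbitrary, $\Kc_{s,u}$ is a singleton $\{K_{s,u}\}$. Stability under composition now reads $K_{s,t}K_{t,u}=K_{s,u}$.
\end{proof}

The rest of the section proves Proposition \ref{propTraj}. We begin by showing that a minimal system has some automatic continuity in time.

\begin{lemma}[Continuity]\label{lmCont}~
\begin{enumerate}
\item[i)] For $b>0$ and $f\in H_b^k$, $\ \diam(\Kc_{t,b}f)\to0$ as $t\uparrow b$.
\item[ii)] For $a\geq0$ and $h\in H_a^k$, $\ \diam\{K^*h\ |\ K\in\Kc_{a,t}\}\to0$ as $t\downarrow a$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) For $t<b$ let $m_t:=\min\{\|Kf\|\ |\ K\in\Kc_{t,b}\}$. Composing on the left with a contraction does not increase $\|Kf\|$. Hence $m_t$ is non-decreasing in $t$; let $m$ be its limit as $t\uparrow b$. Replace $\Kc_{t,b}$ by $\{K\in\Kc_{t,b}\ |\ \|Kf\|\leq m\}$ for every $t<b$, and keep the other sets. The new sets are non-empty, closed and convex, and they are stable under composition for the same reason. By minimality, $\|Kf\|\leq m$ for all $t<b$ and $K\in\Kc_{t,b}$. If $x,y\in\Kc_{t,b}f$, their midpoint lies in the same set, so
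\[
\|x-y\|^2=2\|x\|^2+2\|y\|^2-4\Big\|\frac{x+y}2\Big\|^2\leq4(m^2-m_t^2).
\]

ii) For $t>a$ let $m_t:=\min\{\|K^*h\|\ |\ K\in\Kc_{a,t}\}$. Composing $K$ on the right with a contraction does not increase $\|K^*h\|$, so $m_t$ increases to a limit $m$ as $t\downarrow a$. Imposing $\|K^*h\|\leq m$ in all the sets $\Kc_{a,t}$, $t>a$, defines a subsystem, and we conclude as in i).
\end{proof}

Trajectories will be built backwards in time. We have no lower bound on the length of the steps, so we allow transfinitely many of them. A \emph{subdivision} of $[s,u]$ is a closed set $Q\subset[s,u]$ which contains $s$ and $u$ and has no strictly increasing infinite sequence. Every non-empty subset of $Q$ has a largest element, so induction and recursion can be performed downwards along $Q$. Each $b\in Q\setminus\{s\}$ has a predecessor $b^-:=\max(Q\cap[s,b))$, and the intervals $(b^-,b]$ form a partition of $(s,u]$. A point $a\in Q\setminus\{u\}$ is either a predecessor, or a \emph{limit point}, meaning that $a=\inf(Q\cap(a,u])$.

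The next lemma says that no error is created at limit points.

\begin{lemma}[Comparison]\label{lmComp}
Let $f,f'$ be trajectories on a subdivision $Q$ of $[s,u]$, with $f_u=f'_u$, and let $\eps>0$. If
\begin{equation}\label{eqStep}
\|f'_{b^-}-f_{b^-}\|\leq\|f'_b-f_b\|+\eps(b-b^-)\qquad\text{for all }b\in Q\setminus\{s\},
\end{equation}
then $\|f'_a-f_a\|\leq\eps(u-a)$ for all $a\in Q$.
\end{lemma}

\begin{proof}
We use downward induction. The bound holds at $u$, and \eqref{eqStep} carries it from $b$ to $b^-$. Let $a$ be a limit point, assume the bound on $Q\cap(a,u]$, and set $h:=f'_a-f_a$. For $b\in Q\cap(a,u]$ write $f_a=Kf_b$ and $f'_a=K'f'_b$ with $K,K'\in\Kc_{a,b}$. Then
\begin{align*}
\|h\|^2&=\langle h,K'(f'_b-f_b)\rangle+\langle K'^*h-K^*h,f_b\rangle\\
&\leq\eps(u-a)\|h\|+\|K'^*h-K^*h\|\,\|f_u\|.
\end{align*}
By Lemma \ref{lmCont} ii), the last term tends to $0$ as $b\downarrow a$.
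\end{proof}

A \emph{slice} of $\Kc_{a,b}$ is a non-empty set of the form
\begin{equation}\label{eqSlice}
\{K\in\Kc_{a,b}\ |\ \langle h,Kp\rangle>c\},\qquad\text{with }l\geq1,\ h\in H_a^l,\ p\in H_b^l,\ c\in\R.
\end{equation}

\begin{definition}[Scheme]
Let $\eps>0$. An \emph{$\eps$-scheme} on $[s,u]$ is a trajectory $(f_t)$ on a subdivision $Q$ of $[s,u]$ such that, for every $b\in Q\setminus\{s\}$,
\begin{enumerate}
\item[a)] $b-b^-\leq\eps$ and $\diam(\Kc_{b^-,b}f_b)\leq\eps$,
\item[b)] $\|Kf_b-f_{b^-}\|\leq\eps(b-b^-)$ for all $K$ in some slice of $\Kc_{b^-,b}$.
\end{enumerate}
For $f\in H_u^k$, we denote by $R_{s,u}(f,\eps)\subset\Kc_{s,u}f$ the set of values $f_s$ of all $\eps$-schemes on $[s,u]$ with $f_u=f$.
\end{definition}

Condition b) will make successive schemes converge in norm. Condition a) will take care of the times which lie in none of the subdivisions. Note that gluing two $\eps$-schemes gives an $\eps$-scheme, and so does deleting some coordinates of an $\eps$-scheme. An $\eps$-scheme is also an $\eps'$-scheme for every $\eps'\geq\eps$.

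\begin{lemma}[Existence of schemes]\label{lmEx}
The sets $R_{s,u}(f,\eps)$ are non-empty.
\end{lemma}

\begin{proof}
We construct decreasing times $t_\alpha\in[s,u]$, indexed by ordinals, and a trajectory on them. Start with $t_0:=u$ and $f_u:=f$. At a limit ordinal, take the infimum of the previous times and extend the trajectory to it.

Suppose that $b=t_\alpha>s$ and $f_b$ are defined. By Lemma \ref{lmCont} i), choose $a\in[s,b)$ with $b-a\leq\eps$ and $\diam(\Kc_{a,b}f_b)\leq\eps$, and set $t_{\alpha+1}:=a$. Let
\[
\rho:=\sup\{\|x\|\ |\ x\in\Kc_{a,b}f_b\},\qquad\eta:=\tfrac12\eps^2(b-a)^2,
\]
and choose $f_a\in\Kc_{a,b}f_b$ with $\|f_a\|^2>\rho^2-\eta$. The condition $\langle f_a,Kf_b\rangle>\rho^2-\eta$ then defines a slice of $\Kc_{a,b}$, on which
\[
\|Kf_b-f_a\|^2\leq2\rho^2-2(\rho^2-\eta)=\eps^2(b-a)^2.
\]
A strictly decreasing transfinite sequence of real numbers is countable, so the construction reaches $s$. The times obtained form a subdivision, and the trajectory is an $\eps$-scheme.
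\end{proof}

This construction gives no control on the final value $f_s$. The key observation is that minimality restores such a control. We write $\cco$ for the closed convex hull.

\begin{lemma}[Abundance of schemes]\label{lmAb}
For all $s<u$, $k\geq1$, $f\in H_u^k$ and $\eps>0$,
\[
\Kc_{s,u}f\subset\cco R_{s,u}(f,\eps).
\]
\end{lemma}

\begin{proof}
Let $\Kc'_{s,u}$ be the set of $K\in\Kc_{s,u}$ such that
\begin{equation}\label{eqAb}
Kf\in\cco R_{s,u}(f,\eps)
\end{equation}
for all $k$, all $f\in H_u^k$ and all $\eps>0$. By minimality, it suffices to prove that $\Kc'$ is a convex system.

Closed convex subsets of a Hilbert space are weakly closed. So each condition \eqref{eqAb} defines a closed convex subset of $\Kc_{s,u}$. Given finitely many pairs $(f^i,\eps_i)$, juxtapose the $f^i$ into a single vector $f$ and let $\eps:=\min_i\eps_i$. By Lemma \ref{lmEx} there is $K\in\Kc_{s,u}$ with $Kf\in R_{s,u}(f,\eps)$. Deleting coordinates, we get $Kf^i\in R_{s,u}(f^i,\eps_i)$ for every $i$. Hence $\Kc'_{s,u}\neq\emptyset$ by compactness.

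Now let $A\in\Kc'_{s,t}$, $B\in\Kc'_{t,u}$, $f\in H_u^k$ and $\eps>0$. For every $x\in R_{t,u}(f,\eps)$, gluing gives $R_{s,t}(x,\eps)\subset R_{s,u}(f,\eps)$, and therefore $Ax\in\cco R_{s,u}(f,\eps)$. Since $A$ is linear and continuous, this conclusion extends to every $x\in\cco R_{t,u}(f,\eps)$, in particular to $x=Bf$. Thus $AB\in\Kc'_{s,u}$.
\end{proof}

\begin{lemma}[Refinement]\label{lmRef}
Let $(g_t)_{t\in Q}$ be an $\eps$-scheme on $[s,u]$ with $g_t\in H_t$, and let $\eps'>0$. There is an $\eps'$-scheme $(g'_t)_{t\in Q'}$ on $[s,u]$ such that $Q\subset Q'$, $g'_u=g_u$ and
\[
\|g'_t-g_t\|\leq\eps(u-s)\qquad\text{for all }t\in Q.
\]
\end{lemma}

\begin{proof}
We construct $g'$ by downward recursion along $Q$, starting from $g'_u:=g_u$. At a limit point of $Q$, we extend the trajectory already constructed to its right.

Suppose that the construction has reached $b\in Q\setminus\{s\}$. Write the slice given by condition b) for $g$ in the form \eqref{eqSlice}, and apply Lemma \ref{lmAb} on $[b^-,b]$ to the vector $(p,g'_b)\in H_b^{l+1}$. As the slice is non-empty, the linear form $(x,y)\mapsto\langle h,x\rangle$ exceeds $c$ somewhere on $\Kc_{b^-,b}(p,g'_b)$. It therefore exceeds $c$ at some point
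\[
(x,y)\in R_{b^-,b}\big((p,g'_b),\eps'\big).
\]
Take an $\eps'$-scheme on $[b^-,b]$ leading from $(p,g'_b)$ to $(x,y)$, and glue its last coordinate to the trajectory already constructed. In particular $g'_{b^-}=y$. We have $(x,y)=(Kp,Kg'_b)$ for some $K\in\Kc_{b^-,b}$, and this $K$ lies in the slice because $\langle h,x\rangle>c$. Hence
\begin{equation}\label{eqRef}
\|g'_{b^-}-g_{b^-}\|\leq\|K(g'_b-g_b)\|+\|Kg_b-g_{b^-}\|\leq\|g'_b-g_b\|+\eps(b-b^-).
\end{equation}

Let $Q'$ be the union of $Q$ and of the subdivisions inserted in the intervals $[b^-,b]$. A strictly increasing sequence in $Q'$ would eventually stay in one of these intervals, which is impossible. A decreasing sequence in $Q'$ either eventually stays in one of them or converges to a point of $Q$. So $Q'$ is a subdivision and $g'$ is an $\eps'$-scheme. By \eqref{eqRef}, Lemma \ref{lmComp} applies to $g$ and to the restriction of $g'$ to $Q$, and gives the required bound.
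\end{proof}

\begin{proof}[Proof of Proposition \ref{propTraj}]
\emph{Step 1: a trajectory on a dense set.} Lemmas \ref{lmEx} and \ref{lmRef} provide $2^{-n}$-schemes $(g^n_t)_{t\in Q_n}$ on $[s,u]$ such that $g^n_u=g$, $Q_n\subset Q_{n+1}$, and $\|g^{n+1}_t-g^n_t\|\leq2^{-n}(u-s)$ for $t\in Q_n$. Let $D:=\bigcup_nQ_n$. For $t\in D$, the sequence $g^n_t$ converges in norm to some $g_t\in H_t$, and
\[
\|g_t-g^n_t\|\leq2^{1-n}(u-s)\qquad\text{for all }t\in Q_n.
\]
For $a<b$ in $D$ and large $n$ we have $\dist(g_a,\Kc_{a,b}g_b)\leq\|g_a-g_a^n\|+\|g_b-g_b^n\|$. As $\Kc_{a,b}g_b$ is closed, $(g_t)$ is a trajectory on $D$. Moreover, if $a<b$ are consecutive points of $Q_n$, condition a) gives
\begin{equation}\label{eqDiam}
b-a\leq2^{-n}\qquad\text{and}\qquad\diam(\Kc_{a,b}g_b)\leq\delta_n:=2^{-n}\big(1+4(u-s)\big).
\end{equation}

\smallskip\noindent
\emph{Step 2: the remaining times.} For each $t\in[s,u]\setminus D$, define $g_t$ by extending to $t$ the trajectory on $D\cap(t,u]$. Then
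\begin{equation}\label{eqHalf}
g_r\in\Kc_{r,b}g_b\qquad\text{whenever }b\in D\text{ and }s\leq r<b.
\end{equation}
It remains to prove that $g_r\in\Kc_{r,t}g_t$ when $s\leq r<t<u$ and $t\notin D$. Let $a<t<b$ be the consecutive points of $Q_n$ which surround $t$, with $n$ so large that $r<a$. Pick any $B\in\Kc_{a,t}$. By \eqref{eqHalf}, both $g_a$ and $Bg_t$ belong to $\Kc_{a,b}g_b$, so $\|g_a-Bg_t\|\leq\delta_n$ by \eqref{eqDiam}. By \eqref{eqHalf} again, $g_r=Ag_a$ for some $A\in\Kc_{r,a}$. Therefore
\[
\dist(g_r,\Kc_{r,t}g_t)\leq\|Ag_a-ABg_t\|\leq\delta_n.
\]
Letting $n\to\infty$ shows that $(g_t)$ is a trajectory on $[s,u]$. This proves the proposition, and with it Theorem \ref{thmSel}.
\end{proof}

\end{document}
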